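\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\tr{{\rm tr}\,}
\def\H{{\mathcal H}}
\def\la{\lessapprox}
\def\eps{\varepsilon}
\def\lcol{\lambda_{\rm col}}

\begin{document}

\title{The smallest singular value of random rectangular matrices
with an arbitrary symmetric distribution of entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an $N\times n$ matrix with i.i.d.\ symmetric entries, where $N/n\to t>1$. The law of the entries is otherwise arbitrary and may depend on $n$. We define a non-random number $\lambda_*(t)$ by one recursive distributional equation and one Chernoff condition. We prove that, for all $1<t_-<t<t_+$ and $\eps>0$,
$$\P\bigl\{(1-\eps)\lambda_*(t_-)\le s_n(A)^2\le(1+\eps)\lambda_*(t_+)\bigr\}\to1$$
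uniformly over all such laws. This is a Bai--Yin theorem with no assumption on moments, tails or sparsity.
\end{abstract}

\section{Introduction}

For an $N\times n$ matrix $A$, let $s_n(A)=\min_{\|x\|=1}\|Ax\|$. Suppose that the entries are i.i.d.\ and $N/n\to t>1$. If they have a fixed centered law of variance one, then $s_n(A)^2/n\to(\sqrt t-1)^2$. Z.D.~Bai and Y.Q.~Yin \cite{BY} proved this under a fourth moment condition, which K.~Tikhomirov \cite{T2} removed. In \cite{T1}, the starting point of this paper, Tikhomirov showed that the bound $s_n(A)\ge c\sqrt N$ requires no moments at all, only some anti-concentration of the entries. That theorem leaves open how large $s_n(A)$ really is when the variance is infinite or the law changes with $n$.

Partial answers are known for special families. For tails of order $x^{-\alpha}$, $\alpha<2$, Z.~Bao, J.~Lee and X.~Xu \cite{BLX} obtained an upper bound of order $n^{1/\alpha}(\log n)^{1/2-1/\alpha}$. Y.~Han \cite{Han} proved a lower bound that matches it up to a power of $\log n$. I.~Dumitriu and Y.~Zhu \cite{DZ} extended the Bai--Yin limit to sparse matrices of degree much larger than $\log n$, and outliers of Bernoulli matrices of logarithmic degree are studied in \cite{DWWZ}. For the {\it largest} singular value, A.~Seginer \cite{Seg} found the order of magnitude for every centered law.

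We determine the first-order asymptotics of $s_n(A)$ for every symmetric law. Let $\xi$ be distributed as an entry. Below, subscripts denote independent copies. For random variables $v\in[0,1]$ and $u>0$, put
$$S_t(v)=\sum_{i\le {\rm Poisson}(tn)}\xi_i^2v_i,\qquad
R(u)=\Bigl(1+\sum_{j=1}^n\frac{\xi_j^2}{u_j}\Bigr)^{-1},$$
$$I_t(v,\lambda)=\sup_{\theta\ge0}\bigl(tn\,\E(1-e^{-\theta\xi^2v})-\theta\lambda\bigr).$$
Chernoff's inequality reads $\P\{S_t(v)\le\lambda\}\le e^{-I_t(v,\lambda)}$. Given $\lambda>0$, iterate the map
\begin{equation}\label{map}
v\mapsto R\bigl((S_t(v)-\lambda)_++\lambda/\log n\bigr),
\end{equation}
starting from $v\equiv1$. The laws decrease to the largest fixed point $v_{t,\lambda}$. We call $\lambda$ {\it $t$-admissible} if
$$I_t(v_{t,\lambda},\lambda)\ge\log n.$$
Let $\lambda_*(t)$ be the supremum of the $t$-admissible numbers, or zero if there are none. It depends on $n$ and on the law of $\xi$.

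\begin{theor}\label{main}
Let $1<t_-<t<t_+$, $\eps>0$ and $N/n\to t$. For each $n$, let $A$ be an $N\times n$ matrix with i.i.d.\ entries having any symmetric law, which may depend on $n$. Then
$$\P\bigl\{(1-\eps)\lambda_*(t_-)\le s_n(A)^2\le(1+\eps)\lambda_*(t_+)\bigr\}\to1.$$
\end{theor}

Since the sequence of laws is arbitrary, the convergence is uniform over all symmetric laws. The variable $v$ models one minus the leverage of a row, and $S_t(v)-\lambda$ models the Schur complement of a column in $A^TA-\lambda$. Admissibility says that none of the $n$ Schur complements is expected to be negative. It can fail because the fixed point collapses at the edge of the bulk, or because one column is atypically short. For illustration, when $\xi=\pm n^{-1/2}$ the sums concentrate and \eqref{map} reduces to the scalar equation $1/v=1+1/(tv-\lambda)$. For $\lambda<t$, this has a solution with $tv>\lambda$ exactly when $\lambda\le(\sqrt t-1)^2$.

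Some freedom in $t$ is natural. If $\P\{\xi\ne0\}=(\log n)/N$, then $A$ has a zero column with probability tending to $1-1/e$.

The order of magnitude can be read off without solving any equation. Put
$$\lcol(t)=\sup_{\theta>0}\theta^{-1}\bigl(tn\,\E(1-e^{-\theta\xi^2})-\log n\bigr)_+ .$$
This is the Chernoff approximation to the least squared length among $n$ columns of height $tn$. We obtain a counterpart of Seginer's theorem at the lower edge.

\begin{cor}\label{order}
In the setting of Theorem~\ref{main} there is $c>0$, depending only on $t$, such that
$\P\{\lcol(c)\le s_n(A)^2\le\lcol(t_+)\}\to1$.
\end{cor}

For tails of order $x^{-\alpha}$, $\alpha<2$, this shows that the upper bound of \cite{BLX} has the right order, as predicted in \cite{Han}. For tails $(\log x)^{-\beta}$ it gives $\log s_n(A)\asymp(n/\log n)^{1/\beta}$. Unlike \cite{T1}, we assume symmetry, do not add a non-random shift, and give no rate for the probability.

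Several ingredients of the proof have precedents. Recursions like \eqref{map} describe the bulk of heavy-tailed matrices \cite{BDG,BCC}. Exchanging constraints for external fields is the interpolation of S.~Franz and M.~Leone \cite{FL}. Following a spectral potential row by row is in the spirit of \cite{SV}. The perturbation in Section~\ref{bulk} is related to the pinning of \cite{Pin}. What appears to be new is an interpolation precise enough to exclude a single eigenvalue, together with a form of pinning that works at all scales of the entries at once.

\section{Preliminaries}

All objects depend on $n$. Positive constants $c,C$ may depend on the fixed parameters, but not on $n$ or on the law of $\xi$. By rescaling $\xi$ we will normalize the threshold under study to $1$. Fix $\gamma\in(0,1/20)$ and put
$$\lambda_k=1-(k+1)\gamma\ \ (0\le k\le4),\qquad z_p=-1-1/p\ \ (p\in{\mathbb N}),$$
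$$\phi(x)=\frac{x}{1+x},\qquad q(s)=\E\min(1,\xi^2/s).$$
The symbol $\preceq$ is the positive semidefinite order, and numbers are identified with scalar matrices. We write $\E_\pm$, $\P_\pm$ for averaging over the signs of the $\xi_i$ with their absolute values fixed.

For non-negative random variables, $X\la Y$ means that they can be coupled so that $X\le(1+o(1))Y$ with probability $1-o(1)$. We write $X\approx Y$ if also $Y\la X$. A law on $[0,\infty]$ is determined by the averages of $\phi(\theta\,\cdot)$, $\theta>0$. Hence, by compactness, $X\approx Y$ if and only if $\E\phi(X/s)-\E\phi(Y/s)\to0$ for every sequence of scales $s=s(n)>0$. A finite array is identified with its empirical law.

A variable $u$ is {\it regular} if $u\ge c$ and $\E(nq(u))^2\le C$. The second condition holds if $\P\{u\le s\}\le Ce^{-cnq(s)}$ for all $s$, since then $nq(u)$ has an exponential tail. If $a>0$ is fixed and $\E v\ge c$, the inequality $1-e^{-xv}\ge v(1-e^{-x})$ gives
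\begin{equation}\label{tail}
\P\{S_a(v)\le s\}\le e\,\E e^{-S_a(v)/s}\le e^{1-cnq(s)}.
\end{equation}
Thus every $u\ge c(1+S_a(v))$ is regular.

\begin{lemma}\label{arrays}
Let $y\la y'$ be non-random arrays of lengths $(a+o(1))n$. Assume either that $1/y$ is regular, or that $y,y'\le1$ and $\E y'\ge c$. Then $1+\sum\xi_i^2y_i\la1+\sum\xi_i^2y_i'$.
\end{lemma}
\begin{proof}
Reorder so that $y_i\le(1+o(1))y_i'$ outside a set $J$ of size $o(n)$. In the first case,
$$\E\min\Bigl(1,\sum_{i\in J}\xi_i^2y_i\Bigr)\le\sum_{i\in J}q(1/y_i)\le C\sqrt{|J|/n}.$$
In the second case $u=1+\sum_{i\notin J}\xi_i^2y_i'$ is regular, as in \eqref{tail}. Therefore $\E\min(1,\sum_{i\in J}\xi_i^2/u)\le|J|\,\E q(u)=o(1)$.
\end{proof}

Apply the lemma to i.i.d.\ samples, using the Glivenko--Cantelli and Markov inequalities. It shows that $R$ preserves $\la$ on regular variables, and that $v\mapsto c+S_a(v)$ preserves $\la$ when the means are bounded below. In both cases the sample may be replaced by an equivalent array satisfying the same bound.

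We need a second order. For $v,w\in[0,1]$ and $K\ge1$, write $v\le_Kw$ if $\E h(v)\le K\,\E h(w)$ for all continuous concave non-decreasing $h$ with $h(0)=0$. It suffices to test $h(x)=\min(\theta x,1)$, $\theta\ge1$. We use three facts.
\begin{itemize}
\item[(O1)] If $v\la w$ and $\E w\ge c$, then $v\le_{1+o(1)}w$.
\item[(O2)] If $v\le_Kw$, then $I_t(v,\lambda)\le I_{Kt}(w,\lambda)$. Moreover, there are a coupling and a $\sigma$-algebra $\mathcal F$, for which $S_{Kt}(w)$ is measurable, such that $\E(S_t(v)\,|\,\mathcal F)\le S_{Kt}(w)$.
\item[(O3)] If $\E(u\,|\,\mathcal F)\le u'$, then $R(u)\le_1R(u')$.
\end{itemize}
The first is immediate. For the second, multiply $v$ by an independent Bernoulli$(1/K)$ variable to get $\tilde v\le_1w$. Strassen's theorem \cite{Str} gives a coupling with $\E(\tilde v\,|\,w)\le w$, and we use it in each term of the sum. The third is Jensen's inequality, since $R$ is concave and increasing in each $u_j$.

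The next lemma turns approximate solutions into admissibility.

\begin{lemma}\label{approx}
Fix $t<t'$ and $0<\lambda''<\lambda'<\lambda$. Suppose that $\E w\ge c$, $I_t(w,\lambda)\ge\log n$ and
$w\la R\bigl(\max(S_t(w),\lambda)-\lambda'\bigr)$.
Then for large $n$ the number $\lambda''$ is $t'$-admissible, and $\E v_{t',\lambda''}\ge ct/t'$.
\end{lemma}
\begin{proof}
Let $K=t'/t$, and let $v^k$ be the iterates defining $v_{t',\lambda''}$. By (O2) it suffices to prove $w\le_Kv^k$ for all $k$. This is clear for $v^0\equiv1$. Assume it for $k$, and couple $S=S_t(w)$ with $S'=S_{t'}(v^k)$ as in (O2). Put
$$u=\max(S,\lambda)-\lambda',\qquad u'=(S'-\lambda'')_++\lambda''/\log n.$$
Then $\E(u\,|\,\mathcal F)\le u'$ outside the event $\mathcal B=\{\lambda\P(S\le\lambda\,|\,\mathcal F)>\lambda'-\lambda''\}$. By Markov's inequality and \eqref{tail}, $\P(\mathcal B)\le C\min(n^{-1},e^{-cnq(1)})$.

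Let $u''$ equal $u'$ off $\mathcal B$ and $\infty$ on $\mathcal B$. The difference $X=1/R(u')-1/R(u'')$ satisfies
$\E\min(1,X)\le C\P(\mathcal B)\,nq(1)\log n=o(1)$.
Hence $w\la R(u)\le_1R(u'')\la v^{k+1}$, uniformly in $k$, and (O1) completes the induction.
\end{proof}

We also need a converse to Chernoff's inequality.

\begin{lemma}\label{cramer}
Let $w_1,\dots,w_N\in[0,1]$ be non-random with $\E w\ge c$ and $N\asymp n$. Fix $0<\lambda<\lambda'$, and assume $I:=I_{N/n}(w,\lambda)\le\log n$. Then $X=\sum\xi_i^2w_i$ satisfies $\P\{X\le\lambda'\}\ge e^{-I}n^{-o(1)}$.
\end{lemma}
\begin{proof}
If $\E X\le\lambda$, use Markov's inequality. Otherwise the supremum defining $I$ is attained at some $\theta>0$. With $x_i=\theta\xi_i^2w_i$, we have $\sum\E x_ie^{-x_i}=\theta\lambda$ and
$$I=\sum\E(1-e^{-x_i}-x_ie^{-x_i})\ge c\sum\E\min(1,x_i^2)\ge cn\,q(1/\theta)^2.$$
So $\E e^{-x_i}=1-o(1)$ uniformly in $i$. Let $\P_\theta$ have density proportional to $e^{-\theta X}$. Under $\P_\theta$, the mean of $X$ is $(1+o(1))\lambda$ and its variance is at most $C\theta^{-2}\log n$. The relative entropy of $\P_\theta$ is at most $(1+o(1))I$, because ${\rm Ent}(h)\le\E(h\log h-h+1)$ for $h=e^{-x_i}$.

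If $\theta\ge(\log n)^{2/3}$, then $\P_\theta\{X\le\lambda'\}\to1$, and the entropy inequality gives the claim. Otherwise use $\P_\theta\{X\le\lambda'\}\ge c$ and $d\P/d\P_\theta\ge\E e^{-\theta X}=e^{-(1+o(1))(I+\theta\lambda)}$.
\end{proof}

A {\it Stieltjes function} has the form $g(z)=\int\frac{1+x}{x-z}\,\pi(dx)$, where $\pi$ is a finite measure on $[0,\infty]$. Together with $g\equiv\infty$, these functions form a compact space. The reciprocals of non-zero Stieltjes functions are exactly the non-zero complete Bernstein functions of $-z$. Both classes are closed under sums and finite pointwise limits \cite{SSV}. In particular, $\phi(g)$ is a Stieltjes function whenever $g$ is. We say that $g$ {\it has a gap} if $\pi([0,1-\gamma/2))=0$. Put
$$\psi(x)=\frac1{\max(x,\lambda_0)-\lambda_1},\qquad g^\sharp=\int(1+x)\psi(x)\,\pi(dx).$$
The functional $g^\sharp$ is continuous and comparable to $g(-1)$. It equals $g(\lambda_1)$ if $\pi([0,\lambda_0))=0$.

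\begin{lemma}\label{cont}
Let $g_n,g_n'$ be random Stieltjes functions, with $g_n'$ having a gap. Suppose that $\E\phi(\theta g_n(z_p))-\E\phi(\theta g_n'(z_p))\to0$ for all $p$ and all rational $\theta>0$. If $g_n\to g$ and $g_n'\to g'$ in law along a subsequence, then almost surely $g$ is infinite or has a gap, and $g^\sharp$ has the law of $g'(\lambda_1)$. Consequently, if $g_n(z_p)\approx g_n'(z_p)$ for all $p$, then $g_n^\sharp\approx g_n'(\lambda_1)$.
\end{lemma}
\begin{proof}
The Stieltjes functions $\E\phi(\theta g)$ and $\E\phi(\theta g')$ agree at the points $z_p$, so they coincide. The second has a gap. Hence almost surely $\phi(\theta g)$ has a gap for every rational $\theta$. If $g$ is finite, divide by $\theta$ and let $\theta\to0$ to see that $g$ has a gap. Evaluating the identity at $\lambda_1$ identifies the law of $g^\sharp$. For the last claim, apply this at every sequence of scales.
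\end{proof}

Let $A$ have rows $r_i$ and columns $a_j$, and let $D\succeq0$ and $W\succeq1$ be diagonal. Set
$$M=D+A^TW^{-1}A,\quad G(z)=(M-z)^{-1},\quad V(z)=\bigl(W+A(D-z)^{-1}A^T\bigr)^{-1}.$$
With superscripts indicating a deleted column or row, the Schur complement formula gives
\begin{equation}\label{schur}
1/G_{jj}=D_j-z+a_j^TV^{(j)}a_j,\qquad 1/V_{ii}=W_i+r_i^TG^{(i)}r_i.
\end{equation}

We can now describe the proof. Suppose that $1$ is admissible, with fixed point $v^*$. A diagonal matrix with i.i.d.\ entries $S_t(v^*)$ is then essentially bounded below by $1$. We gradually remove the summands $\xi^2v^*$ from this diagonal and add genuine rows at a slightly higher rate. Section~\ref{bulk} shows that the leverages along the way stay at least as favorable as $v^*$. Section~\ref{edge} shows that a row then lifts the bottom of the spectrum at least as much as the weights it replaces. For the upper bound, we construct an approximate solution of \eqref{map} from the resolvent of $A$ itself.

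\section{The distribution of the diagonal of the resolvent}\label{bulk}

Fix $a>0$ and $b\ge0$. The diagonal entries of $D$ are independent copies of $S_b(v^*)$, and we write $D$ also for one such copy. Except in Lemma~\ref{tree}, we assume that either $b=0$ and $a>1$, or $b>0$ and $\E v^*\ge c$. For $z<0$, put $T_av=R(D-z+S_a(v))$.

\begin{lemma}\label{unique}
For fixed $z<0$, the map $T_a$ has a unique fixed point $v_a$. It increases stochastically with $a$, and $\E v_a\ge1-\frac{n+1}{an}$. Let $u_a=D-z+S_a(v_a)$. Suppose that $\E v\ge c$, $v\approx T_av$ and $u\approx D-z+S_a(v)$. Then for $a'<a<a''$ and every sequence of scales $s$,
$$\E\phi(u_{a'}/s)-o(1)\le\E\phi(u/s)\le\E\phi(u_{a''}/s)+o(1).$$
\end{lemma}
\begin{proof}
Iteration from $0$ and from $1$ produces the least and the largest fixed points. Let $v$ be any fixed point, $S=S_a(v)$ and $u=D-z+S$. Let $v_+$ be defined like $R(u)$ but with $n+1$ terms. With $\xi,u,v$ independent in the middle expression, Mecke's formula gives
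$$\E\frac{S}{D-z+S}=an\,\E\frac{\xi^2v}{u+\xi^2v}=\frac{an}{n+1}\,\E(1-v_+).$$
As $v$ increases, the left side increases and the right side decreases. So the two extreme fixed points give the same $S$ and coincide. The bound on the mean follows from $v_+\le v$.

For the last claim put $w=T_av$. By (O1)--(O3), $T_{a'}w\le_1w\le_1T_{a''}w$. These maps preserve $\le_1$. Iterating them from $0$ and from $1$ respectively gives $v_{a'}\le_1w\le_1v_{a''}$. Now apply (O1), (O2) and Jensen's inequality.
\end{proof}

The next statement shows that the matrix satisfies the same equation after a small perturbation.

\begin{prop}\label{pin}
Let $A$ have $(a+o(1))n$ rows of weight $W_i=1$ and $(1+o(1))n$ columns. One can append $o(n)$ independent rows with non-random weights $W_i\ge1$ so that the following holds. For every $p$ there are random variables $v$, $u$, with $\E v\ge c$ and $u$ regular, such that
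$$u\approx D-z_p+S_a(v),\qquad v\approx R(u).$$
Moreover, for every $\delta>0$ there are events of probability at least $1-\delta$ such that, for any sequence of realizations from these events and every $p$,
$$(V_{ii}(z_p))_i\approx v,\qquad(1/G_{jj}(z_p))_j\approx u,$$
and the second array is regular. Here $i$ runs over the original rows.
\end{prop}
\begin{proof}
Write $z=z_p$, and let $v$ and $u$ have the laws of $V_{11}$ and $1/G_{11}$. A {\it modification} deletes boundedly many rows or columns, or changes boundedly many weights.

We use two properties of an exchangeable positive definite matrix $Y$. It is {\it stable} if, for each fixed $k$,
$$\sup_\theta\E|\phi(\theta Y_{11})-\phi(\theta Y_{11}')|\to0,$$
where $Y'$ is the Schur complement of $k$ other indices. For $V$ or $G$, passing to $Y'$ means deleting $k$ rows or columns. Since $Y_{11}'\le Y_{11}$, stability follows from $Y'_{11}\approx Y_{11}$. The matrix is {\it self-averaging} if $\phi(\theta Y_{11})$ and $\phi(\theta Y_{22})$ have covariance $o(1)$ uniformly in $\theta$. In that case, by monotonicity in $\theta$, its diagonal is $\approx Y_{11}$ on events of probability $1-o(1)$. For $V$, both notions refer to the block of the original rows.

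{\it Step 1: bounds valid for any weights and after any modification.}
We have $0\preceq V\preceq1$ and $\E V_{11}\ge c$. Indeed, if $a>1$, then $V$ fixes every vector that is supported on the original rows and orthogonal to the columns. If $b>0$, use $G\preceq(D-z)^{-1}$ in \eqref{schur}; regularity of $D-z$ gives $\E\exp(-\sum\xi_j^2/(D_j-z))\ge(1-C/n)^{2n}$.

Replacing one column changes $\tr V$ by $O(1)$. By McDiarmid's inequality, $\tr V\ge cn$ with probability $1-e^{-cn}$. The restricted invertibility theorem \cite{SS} says that an $m\times m$ matrix $0\preceq V\preceq1$ with trace at least $\alpha m$ has a principal submatrix $V_{JJ}\succeq\alpha/4$ with $|J|\ge\lfloor\alpha m/4\rfloor$. For an independent column $x$ we get $x^TVx\ge c\|x_J-y\|^2$, where $y$ is independent of $x_J$ given $V$. By symmetry, $|x_i-y_i|\ge|x_i|$ with probability at least $1/2$. Hence
\begin{equation}\label{spread}
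\P\{x^TVx\le s\}\le Ce^{-cnq(s)}.
\end{equation}
By \eqref{schur}, $u$ is regular.

{\it Step 2: the weights.}
Let $m=\lfloor\log n\rfloor$. For each $p,k\le m$, append a class of $\lceil n^{2/3}\rceil$ rows of weight $1+\theta_{pk}$. Let $L_{pk}$ be the average of $\theta_{pk}V_{ii}(z_p)$ over this class. By \eqref{schur}, $\theta_{pk}V_{ii}=\phi(\theta_{pk}v_i)$, where $v_i\in[(1+\|r_i\|^2)^{-1},1]$ is the value that $V_{ii}$ would have with $W_i=1$. Thus $\E L_{pk}$ tends to $0$ and $1$ as $\theta_{pk}$ tends to $0$ and $\infty$, uniformly in the other weights. By the Poincar\'e--Miranda theorem we can arrange that $\E L_{pk}=k/(m+1)$ for all $p,k$.

The block of $\theta_{pk}V$ indexed by the class lies between $0$ and $1$. A modification, or the replacement of a column, perturbs it by bounded rank and so changes $L_{pk}$ by $O(n^{-2/3})$. By McDiarmid's inequality, $L_{pk}-k/(m+1)\to0$ in $L_2$, uniformly in $p,k$ and in every modified model.

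Move one original row into the class. Exchangeability gives $\E\phi(\theta_{pk}V_{11})=k/(m+1)+o(1)$. By monotonicity in $\theta$, the law of $V_{11}$ is the same, up to $\approx$, in all modified models. So $V$ is stable. Now move two original rows into the class. By stability this changes $\phi(\theta_{pk}V_{11})$ and $\phi(\theta_{pk}V_{22})$ by $o(1)$ in $L_1$. They become two random terms of a concentrated average, so their covariance is $o(1)$. Monotonicity extends this to all $\theta$, and $V$ is self-averaging.

{\it Step 3: quadratic forms.}
Let $Y$ be $V$ or $G$, and assume that it is stable. Let $x$ be an independent vector of copies of $\xi$, and let $s=s(n)\ge c$. We claim that
\begin{equation}\label{qf}
\phi(x^TYx/s)-\phi\Bigl(\sum x_i^2Y_{ii}/s\Bigr)\to0\quad\mbox{in probability.}
\end{equation}
First we discard some coordinates and find $y$ such that $nq(s/y)=O(1)$ and $Y_{ii}\le y$ for all remaining $i$.

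Let $Y=V$. If $nq(s)\to\infty$, both terms in \eqref{qf} tend to $1$ by Step~1. So assume $nq(s)=O(1)$, take $y=1$, and discard the appended rows. They contribute $o(s)$ in probability.

Let $Y=G$. For a large fixed $K$, take $1/y=\inf\{s'\ge1:nq(s')\le K\}$ and discard all $j$ with $G_{jj}>y$. Their contribution $X$ to the diagonal sum satisfies $\E\min(1,X)\le\E[nq(u);\,nq(u)>K]\le C/K$. Their quadratic form has sign average $X$. So they are negligible as $K\to\infty$.

Put $p_i=\min(1,x_i^2y/s)$, so that $\E\sum p_i=O(1)$. The set $J=\{i:x_i^2y>s\}$ has bounded expected size. The remaining coordinates outside $J$ have a quadratic form of expectation $O(s)$. Fix a large $L$. If $x_i^2Y_{ii}>Ls$ for some remaining $i$, then $i\in J$. The quadratic form of the coordinates in $J$ is at least $x_i^2Y_{ii}'$, where $Y'$ is the Schur complement of $J\setminus\{i\}$. By stability it exceeds $Ls/2$, outside an event of probability $o(1)$. In this case both terms in \eqref{qf} are close to $1$ in probability as $L\to\infty$.

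It remains to treat the indices with $x_i^2Y_{ii}\le Lsp_i$. For two of them,
$$x_i^2x_k^2Y_{ik}^2\le Lsp_k\cdot x_i^2(Y_{ii}-Y_{ii}'),$$
where now $Y'$ is the Schur complement of $k$. By stability with $\theta=x_i^2/(sp_i)$, the expectation of this term over $Y$, restricted to such indices, is $o(s^2p_ip_k)$. So the off-diagonal sum has second moment $o(s^2)$, which proves \eqref{qf}.

{\it Step 4: conclusion.}
Combine \eqref{schur}, \eqref{qf} for $V$, Step~2 and Lemma~\ref{arrays}. With probability $1-o(1)$, the conditional law of $1/G_{11}$ given the other columns is $\approx D-z+S_a(v)$. This holds in every modified model, so $G$ is stable. We may therefore compute $G_{11}$ without column~2 and $G_{22}$ without column~1. These two values are conditionally independent given the other columns, with asymptotically non-random conditional laws. So $G$ is self-averaging. Now \eqref{schur}, \eqref{qf} for $G$ and Lemma~\ref{arrays} give $v\approx R(u)$. Regularity of the arrays follows from Markov's inequality, and a diagonal argument handles all $p$ together.
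\end{proof}

To pass to positive $z$, we compare with a recursion on a tree.

\begin{lemma}\label{tree}
Let $1$ be $t_1$-admissible, $v^*=v_{t_1,1}$, $a+b\ge t_1$ and $z_*=1-1/\log n$. There is a random function $u(z)$, $z\le z_*$, whose reciprocal is a Stieltjes function with no mass in $[0,z_*)$, such that $v(z)=R(u(z))$ is stochastically larger than $v^*$ and
$$u(z)=D-z+S_a(v(z))+\Delta,\qquad\Delta=\bigl(1-D-S_a(v(z_*))\bigr)_+.$$
Here $\P\{\Delta>0\}\le1/n$.
\end{lemma}
\begin{proof}
Take a tree in which each column vertex carries a copy of $D$ and has Poisson$(an)$ row children. Each row vertex has $n$ column children, and each edge carries a copy of $\xi$. On this tree, iterate $v\mapsto R((D+S_a(v)-1)_++1/\log n)$ from $v\equiv1$. The values at each vertex decrease to a limit $v(z_*)$, which dominates $v^*$ in law because $a+b\ge t_1$. This defines $\Delta$ at each column vertex, and admissibility gives $\P\{\Delta>0\}\le1/n$.

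Keep these values of $\Delta$ and iterate the displayed recursion, for all $z\le z_*$, from $v\equiv1$. The iterates decrease and stay above $v(z_*)$. By induction, each iterate of $u$ is a complete Bernstein function of $z_*-z$, with value at least $1/\log n$ at $z_*$. The limit has the required properties.
\end{proof}

\begin{prop}\label{base}
Let $1$ be $t_1$-admissible, $t_1>1$, and let $v^*=v_{t_1,1}$ satisfy $\E v^*\ge c$. Let $0<a_1<a_2$ and $a_1+b\ge t_1$. After passing to a subsequence, there is $a\in(a_1,a_2)$ for which the matrix $M$ of Proposition~\ref{pin} has the following properties with probability $1-o(1)$. It has $o(n)$ eigenvalues in $[0,\lambda_0]$, and the numbers $\bar g_j=\psi(M)_{jj}$ satisfy
\begin{equation}\label{lev}
v^*\le_{1+o(1)}\Bigl(1+\sum\xi_j^2\bar g_j\Bigr)^{-1}.
\end{equation}
\end{prop}
\begin{proof}
Let $u^\circ=\max(S_{t_1}(v^*),1)-\lambda_1$. Stochastically, $R(u^\circ)\ge v^*$, and the function of Lemma~\ref{tree} satisfies $u(\lambda_1)\ge u^\circ$. Consider the countable list of scales $s$ consisting of $1$ and the $\beta$-quantiles $s_\beta$ of $u^\circ$, for rational $\beta\in(0,1)$.

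By Helly's theorem we may assume that the monotone functions $a\mapsto\E\phi(u_a/(\theta s))$ converge, for all $s$ in the list, all rational $\theta$ and all $z=z_p$. Choose $a$ at which all the limits are continuous. Lemma~\ref{unique} applies to the variables of Proposition~\ref{pin}. By Lemma~\ref{arrays}, it also applies to $u(z_p)$, $v(z_p)$ from Lemma~\ref{tree}. So at the listed scales they give the same limits.

Fix realizations from the events of Proposition~\ref{pin}. Lemma~\ref{cont} applies to $g_n=sG_{jj}$, with $j$ uniformly random, and $g_n'=s/u(z)$. For $s=1$ it shows that the proportion of eigenvalues in $[0,\lambda_0]$ tends to zero. For $s=s_\beta$, since $\bar g_j=G_{jj}^\sharp$, it shows that for each $\eps>0$ the proportion of $j$ with $1/\bar g_j\le s_\beta/(1+\eps)$ is at most $\beta+o(1)$. Hence $u^\circ\la1/\bar g$. The array $1/\bar g$ is regular, so Lemma~\ref{arrays} and (O1) give \eqref{lev}. Finally let $\delta\to0$.
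\end{proof}

\section{Trading diagonal weights for rows}\label{edge}

Let $r=(\xi_1,\dots,\xi_n)$ be a new row. For a non-random $M\succeq0$ and positive numbers $g_j$, put
$$Q=(M+1)^{-1},\qquad v_g=\Bigl(1+\sum\xi_j^2g_j\Bigr)^{-1},\qquad
\Lambda={\rm diag}\Bigl(\E\frac{\xi^2}{1+\xi^2g_j}\Bigr).$$

\begin{lemma}\label{crude}
Assume that $Q_{jj}\le g_j$ for all $j$ and $\E v_g\ge c$. Then $\sum_j\E\phi(\xi^2g_j)\le C$, and for every vector $x$,
\begin{equation}\label{see}
\E\frac{\langle r,x\rangle^2}{1+r^TQr}\ge c\sum_jx_j^2\,\E\frac{\xi^2}{1+\xi^2Q_{jj}}\ge c\,x^T\Lambda x.
\end{equation}
If $Q'$ is obtained from $Q$ by adding at least $cn$ independent rows to $M$, then $\E\,\tr(\Lambda Q')^2\le C/n$.
\end{lemma}
\begin{proof}
We have $\sum\xi_j^2g_j\le C$ with probability at least $c$. So $\prod_j\E e^{-\xi^2g_j}\ge c$, which gives the first bound. Next,
$$\E_\pm\langle r,x\rangle^2(1+r^TQr)\le3\sum\xi_j^2x_j^2\cdot\Bigl(1+\sum\xi_k^2Q_{kk}\Bigr).$$
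By the Cauchy--Schwarz inequality, the left side of \eqref{see} is at least $\frac13\sum_jx_j^2\,\E[\xi_j^2/(1+\sum_k\xi_k^2Q_{kk})]$. In the $j$-th term, restrict to the event $\sum_{k\ne j}\xi_k^2g_k\le C$. This proves \eqref{see}.

By the Sherman--Morrison formula and \eqref{see}, each new row decreases $\tr\Lambda Q$ by at least $c\,\tr(\Lambda Q)^2$ in expectation. Initially $\tr\Lambda Q\le C$, and $\tr(\Lambda Q)^2$ decreases as rows are added. The last claim follows.
\end{proof}

Fix a smooth convex $f$ with $f=0$ on $[0,\infty)$ and $f'=-1$ on $(-\infty,-1]$. Let $f_{\mu,\sigma}(x)=\sigma f((x-\mu)/\sigma)$. For a function $F$, define the {\it gain}
$$H_F(x)=\tr F(M)-\tr F(M+xx^T).$$
If $F$ is convex and non-increasing, then $s\mapsto H_F(\sqrt s\,x)$ is concave and non-decreasing. The following comparison is the core of the proof.

\begin{prop}\label{step}
Let $\mu\in[1/2,1]$ and $\sigma,\rho\in(0,1/10)$. Let $\Pi$ be the spectral projection of $M$ on $[0,\mu+\sigma]$, and put $\hat G(x)=(1-\Pi)(M-x)^{-1}$. Assume that $g_j\ge\max(Q_{jj},\hat G(\mu)_{jj})$, $\E v_g\ge c$ and
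$$\tr\Lambda\Pi\le C\rho^{1/3},\qquad\|\Lambda^{1/2}Q\Lambda^{1/2}\|\le\rho^{1/3}.$$
Let $H$ and $H'$ be the gains of $f_{\mu,\sigma}$ and $f_{\mu+3\sigma,\sigma}$. Then, with $\xi$ independent of $v_g$,
$$\sum_j\E H(\xi\sqrt{v_g}\,e_j)\le\E H(r)+C\sigma^{-12}\rho^{1/24}\,\E H'(r).$$
\end{prop}
\begin{proof}
{\it Step 1: a smooth functional.}
Let $h(z)=d_0+\int\nu(dx)/(x-z)$, where $d_0>0$ and $\nu\ge0$ has finite support in $[0,\infty)$. Its zeros and poles interlace, so
\begin{equation}\label{shift}
h(z)=d_0\exp\int\frac{\zeta(x)\,dx}{x-z},\qquad\zeta={\bf 1}_{\{h<0\}}.
\end{equation}
For $h(z)=1+r^T(M-z)^{-1}r$, the set $\{h<0\}$ consists of the intervals traversed by the eigenvalues when $rr^T$ is added. Hence $H_F(r)=\int|F'|\zeta$ for non-increasing $F$.

Let $y$ be in the range of $\Pi$, and let $d$ be a function of the above form with $\nu$ carried by $(\mu+\sigma,\infty)$. Define
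$$\H(y,d)=\int_0^\mu|f_{\mu,\sigma}'(x)|\,{\bf 1}\{d(x)+y^T(M-x)^{-1}y<0\}\,dx.$$
Then $H(r)=\H(\Pi r,1+r^T\hat Gr)$. The functional $\H$ takes values in $[0,1]$, is even in $y$, vanishes at $y=0$, and decreases when $d$ increases on $[0,\mu]$. Also $\H(sy,s^2d)=\H(y,d)$.

Put $B=C\sigma^{-9}$, and assume $d(-1)\ge1$. Cut $|f'_{\mu,\sigma}|$ off smoothly on the negative axis. By \eqref{shift} and the Helffer--Sj\"ostrand formula \cite{Dav}, $\H$ equals, up to a term independent of $y$, the integral of $\log h(z)$, $h=d+y^T(M-z)^{-1}y$, against a density that is bounded by $B|{\rm Im}\,z|^8$ and supported in $|z|\le C$. For such $z$, the numbers $1$ and $1/(x-z)$, $x\ge0$, lie in a sector of angle at most $\pi-c|{\rm Im}\,z|$. Therefore
$$|h(z)|\ge c|{\rm Im}\,z|\,h(-1)\ge c|{\rm Im}\,z|\,(1+\|y\|^2).$$
Differentiating under the integral, we find that the derivatives of $\H$ in $y$ of order at most four are bounded by $B$, and that
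\begin{equation}\label{size}
\H(y,d)+|\langle y,\nabla\H(y,d)\rangle|\le B\min(1,\|y\|^2).
\end{equation}
Suppress $d$. The expression on the left below is even in $y$ and in $y'$, and vanishes if either is zero. So Taylor's formula gives
\begin{equation}\label{add}
\Bigl|\frac{\H(y+y')+\H(y-y')}2-\H(y)-\H(y')\Bigr|\le B\min(1,\|y\|^2)\min(1,\|y'\|^2).
\end{equation}

{\it Step 2: the unit of error.}
Put
$$\beta_j'=\frac{\xi_j^2\Pi_{jj}}{1+\xi_j^2Q_{jj}},\qquad\Theta=\sum_j\E\beta_j'.$$
We claim that $\Theta\le C\sigma^{-1}\E H'(r)$. By \eqref{see}, $\Theta\le C\,\E[\|\Pi r\|^2/h(-1)]$, where $h=1+r^T(M-z)^{-1}r$. Factor $h=h_1h_2$ by splitting the integral in \eqref{shift} at $\mu+2\sigma$. The residues of $h_1$ have total mass $\int_0^{\mu+2\sigma}\zeta\le H'(r)$. On $[0,\mu+\sigma]$ we have $0<h_2\le Ch_2(-1)/\sigma\le Ch(-1)/\sigma$. Hence $\|\Pi r\|^2\le C\sigma^{-1}h(-1)H'(r)$, which proves the claim.

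{\it Step 3: averaging over the signs.}
Fix the absolute values $|\xi_j|$. Put $\kappa=\rho^{1/20}$, $\hat Q=(1-\Pi)Q$ and $y_j=\xi_j\Pi e_j$. Let $*$ be the first index maximizing $\xi_j^2g_j$. Define
$$Z_j=1+\sum_{k\ne j}\xi_k^2g_k,\qquad Z=Z_*+\xi_*^2\hat Q_{**},\qquad\beta_j=\min(1,\|y_j\|^2/Z).$$
Since $Z\ge1+\xi_j^2\hat Q_{jj}$, we have $\beta_j\le2\beta_j'$ for all $j$. For $j\ne*$ we also have $Z\ge1+\xi_j^2g_j$. If $\xi_*^2g_*\le Z_*/\kappa$, call every index {\it active}. Otherwise only $*$ is active. Consider the two denominators
$$\tilde d=1+\kappa Z+\sum_k\xi_k^2\hat G_{kk},\qquad d_j=Z_j+\xi_j^2\hat G_{jj}.$$
Then $H(\xi_jZ_j^{-1/2}e_j)=\H(y_j,d_j)$. Moreover $Z\le2d_j$, and so $\tilde d\le(1+2\kappa)d_j$, on $[0,\mu]$. By \eqref{size},
\begin{equation}\label{one}
\H(y_j,\tilde d)\ge\H(y_j,d_j)-B\kappa\beta_j'.
\end{equation}
If $j$ is not active, then $Z_j\ge\xi_*^2g_*\ge(1+\xi_j^2g_j)/\kappa$, and so
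\begin{equation}\label{inactive}
\H(y_j,d_j)\le B\kappa\beta_j'.
\end{equation}

For a matrix $Y$, let ${\rm off}(Y)=\sum_{k\ne l}\xi_k\xi_lY_{kl}$. Let $\Gamma$ be the event that $\sup_{0\le x\le\mu}|{\rm off}(\hat G(x))|\le\kappa Z$ for both choices of the sign of $\xi_*$. On $\Gamma$ we have $H(r)\ge\H(\sum y_j,\tilde d)$. We claim that
\begin{equation}\label{signs}
\E_\pm H(r)\ge\sum_{j\ {\rm active}}\Bigl(\H(y_j,\tilde d)-\frac B\kappa\beta_j\sqrt{\P_\pm(\Gamma^c)}\Bigr)-\frac B{\kappa^2}\sum_{k\ne l}\beta_k\beta_l.
\end{equation}
We apply \eqref{size} and \eqref{add} after dividing $\tilde d$ by $\kappa Z$.

If all indices are active, add the $y_j$ one at a time and use \eqref{add}. This compares $\E_\pm\H(\sum y_j,\tilde d)$ with $\sum\H(y_j,\tilde d)$, up to the last term of \eqref{signs}. To remove $\Gamma^c$, use the Cauchy--Schwarz inequality. By \eqref{size} and the Khintchine--Kahane inequality, the $L_2$ norm of $\H(\sum y_j,\tilde d)$ is at most $B\kappa^{-1}\sum\beta_j$.

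If only $*$ is active, note that $\Gamma$ does not depend on the sign of $\xi_*$. On $\Gamma$, average over that sign, apply \eqref{add} to $y_*$ and $\sum_{j\ne*}y_j$, and drop the non-negative term $\H(\sum_{j\ne*}y_j,\tilde d)$. Then use \eqref{size} on $\Gamma^c$. This proves \eqref{signs} in both cases.

{\it Step 4: averaging over the absolute values.}
In each pair $\{k,l\}$, at least one index differs from $*$. By independence,
\begin{equation}\label{pairs}
\E\sum_{k\ne l}\beta_k\beta_l\le4\,\tr(\Lambda\Pi)\,\Theta\le C\rho^{1/3}\Theta.
\end{equation}
The supremum in the definition of $\Gamma$ is at most $|{\rm off}(\hat G(0))|+\int_0^\mu|{\rm off}(\hat G(x)^2)|\,dx$. Each matrix $Y$ occurring here satisfies $0\preceq Y\preceq C\sigma^{-2}\hat Q$. Hence
$$(Y\Lambda Y)_{ll}\le\|\Lambda^{1/2}Y\Lambda^{1/2}\|\,Y_{ll}\le C\sigma^{-4}\rho^{1/3}\hat Q_{ll}.$$
Suppose that $j$ is active. Every pair can be written as $\{k,l\}$ with $k\ne j$ and $2Z\ge\kappa(1+\xi_k^2g_k)$. Indeed, we may take $k\ne*$ unless the pair is $\{j,*\}$ with $j\ne*$, and in that case all indices are active. Consequently
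$$\frac{\E_\pm{\rm off}(Y)^2}{Z^2}\le\frac C\kappa\sum_l\frac{\xi_l^2}{1+\xi_l^2\hat Q_{ll}}\sum_{k\ne j,l}\frac{\xi_k^2Y_{kl}^2}{1+\xi_k^2g_k}.$$
By the first bound of Lemma~\ref{crude}, the conditional expectation of the right side given $\xi_j$ is at most $C\kappa^{-1}\sigma^{-4}\rho^{1/3}$. Chebyshev's and Jensen's inequalities now give
\begin{equation}\label{bad}
\E\sum_{j\ {\rm active}}\beta_j\sqrt{\P_\pm(\Gamma^c)}\le C\bigl(\kappa^{-3}\sigma^{-4}\rho^{1/3}\bigr)^{1/2}\Theta.
\end{equation}
Combining \eqref{one}--\eqref{bad}, we obtain
$$\E H(r)\ge\sum_j\E H(\xi_jZ_j^{-1/2}e_j)-C\sigma^{-11}\rho^{1/24}\Theta.$$
Finally, $1/Z_j$ is independent of $\xi_j$ and at least $v_g$. Step~2 finishes the proof.
\end{proof}

We now carry out the interpolation.

\begin{prop}\label{lower}
Let $1<t_1<t$ and $N/n\to t$. Suppose that $1$ is $t_1$-admissible and that $v^*=v_{t_1,1}$ satisfies $\E v^*\ge c$. Then $\P\{s_n(A)^2\ge\lambda_2\}\to1$.
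\end{prop}
\begin{proof}
We may pass to subsequences freely. Choose $\eps>0$ so that $T=t_1+\eps$ satisfies $2\eps+(1+\eps)T<t$. For $0\le\tau\le T$, let $M_\tau$ be the sum of a Poisson number, of mean $(2\eps+(1+\eps)\tau)n$, of matrices $r_ir_i^T$ and of a diagonal matrix with i.i.d.\ entries $S_{T-\tau}(v^*)$. We couple these matrices by Poisson processes, so that rows appear and diagonal summands disappear as $\tau$ grows. Since $\P\{S_T(v^*)\le1\}\le n^{-T/t_1}$, we have $M_0\succeq1$ with probability $1-o(1)$. It suffices to prove $M_T\succeq\lambda_2$ with probability $1-o(1)$.

{\it Stages.}
Split $[0,T]$ into finitely many stages $[\tau_0,\tau_1]$ of length at most $\eps$. For each stage, apply Proposition~\ref{base} with $b=T-\tau_1$ and $a\in(\tau_0+\eps/2,\tau_0+\eps)$. Build its matrix $M^-$ from rows present at time $\tau_0$ and from the diagonal at time $\tau_1$. With probability $1-o(1)$, at least $\eps n/2$ of those rows remain unused. Define $\Lambda$ from $\bar g_j=\psi(M^-)_{jj}$, and apply Lemma~\ref{crude} to the unused rows.

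We obtain a sequence $\rho_0\to0$, with $\rho_0\ge n^{-1/3}$, and for each stage an event $\mathcal E$ of probability $1-o(1)$. It depends only on the rows present at $\tau_0$ and the diagonal at $\tau_1$. On $\mathcal E$, the bound \eqref{lev} holds, $M^-$ has at most $\rho_0n/2$ eigenvalues in $[0,\lambda_0]$, and throughout the stage
$$M_\tau\succeq M^-,\qquad\tr(\Lambda Q)^2\le\rho_0^{-1/3}/n,\quad\mbox{where }Q=(M_\tau+1)^{-1}.$$
Thus, for $n^{-1/3}\le\rho\le\rho_0$ and any orthogonal projection $P$ of rank at most $2\rho n$,
\begin{equation}\label{small}
\tr(\Lambda Q^{1/2}PQ^{1/2})\le2\rho^{1/3},\qquad\|\Lambda^{1/2}Q\Lambda^{1/2}\|\le\rho^{1/3}.
\end{equation}

{\it The induction.}
Put $\rho_{k+1}=\max(\rho_k^2,n^{-1/3})$ and $\sigma_k=\rho_k^{1/1200}$. Let $k^*$ be the first index with $\rho_{k^*}=n^{-1/3}$. Define
$$\ell_0=\lambda_0,\qquad\ell_{k+1}=\min(\ell_k,\lambda_1)-602\sigma_k.$$
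Then $\ell_k\ge\lambda_1-o(1)$ for $k\le k^*+1$. We prove the following for $k\le k^*$:
\begin{itemize}
\item[$(C_k)$] for each $\tau$, with probability at least $1-n^{-3}$ the matrix $M_\tau$ has at most $\rho_kn$ eigenvalues in $[0,\ell_k]$.
\end{itemize}
Changing one column with its diagonal weight, or adding one row, changes such a count by at most one. By McDiarmid's inequality and Poisson concentration, the count is within $n^{3/5}$ of its median with probability at least $1-n^{-3}$. So it is enough to bound the median by $\rho_kn/2$. In particular, $(C_0)$ holds.

Assume $(C_0),\dots,(C_k)$. Write $\rho=\rho_k$, $\sigma=\sigma_k$, $\eta=\rho^{1/50}$, and set
$$\mu_m=\min(\ell_k,\lambda_1)-3m\sigma,\qquad F=\sum_{m=1}^{200}\eta^{200-m}f_{\mu_m,\sigma}.$$
Fix $\tau$, and consider a realization $M=M_\tau$ in $\mathcal E$ for which all these bounds on the counts hold. We apply Proposition~\ref{step} with $\mu=\mu_m$ and $g_j=\max(\bar g_j,\hat G(\mu)_{jj})$. Since $Q\preceq\psi(M^-)$, and in view of \eqref{small}, it remains only to compare $v_g$ with $v_{\bar g}$.

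Let $\Pi_i$ be the spectral projection of $M$ on $[0,\ell_i]$. Then
$$\hat G(\mu)\preceq\psi(M)+\sum_{i\le k}\sigma_{i+1}^{-1}\Pi_i.$$
The matrix $\tilde G=(M+(\lambda_0-M^-)_+-\lambda_1)^{-1}$ satisfies $\tilde G\preceq\psi(M^-)$. The difference $\psi(M)-\tilde G$ has rank at most $2\rho_0n$ and is $\preceq CQ$. Hence it is $\preceq CQ^{1/2}PQ^{1/2}$ for a projection $P$ of the same rank. By \eqref{small},
$$\E(1-v_g/v_{\bar g})\le\sum_j\Lambda_{jj}(g_j-\bar g_j)\le C\rho_0^{1/3}+C\sum_{i\le k}\rho_i^{1/3}/\sigma_{i+1}=o(1).$$
So \eqref{lev} gives $v^*\le_{1+o(1)}v_g$.

In Proposition~\ref{step}, the error factor is $o(\eta)$. For $m\ge2$, the error is therefore absorbed by the preceding term of $F$. For $m=1$, use $H'\le2$. Since gains are concave in $v$, we conclude that
\begin{equation}\label{drift}
\sum_j\E H_F(\xi\sqrt{v^*}\,e_j)\le(1+o(1))\,\E H_F(r)+\rho^4.
\end{equation}

Let $\Phi_\tau=\tr F(M_\tau)$ and $K=K_0+n\rho^3$. We have $0\le H_F\le2$. Choose the constant $K_0$ so that $x\le e^x-1\le(1+\eps/2)x$ for $0\le x\le2/K_0$. Within a stage, differentiating the Poisson intensities gives
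\begin{align*}
\frac d{d\tau}\E\bigl[1-e^{-\Phi_\tau/K};\mathcal E\bigr]
=n\,\E\Bigl[e^{-\Phi_\tau/K}\Bigl(&\sum_j\bigl(e^{H_F(\xi\sqrt{v^*}e_j)/K}-1\bigr)\\
&-(1+\eps)\bigl(e^{H_F(r)/K}-1\bigr)\Bigr);\mathcal E\Bigr].
\end{align*}
By \eqref{drift}, this is at most $Cn\rho^4/K+C(k+1)/n=o(1)$. The second term accounts for the realizations on which one of the counts is too large. Summing over the finitely many stages, we get
\begin{equation}\label{final}
\E\bigl(1-e^{-\Phi_\tau/K}\bigr)=o(1)\quad\mbox{uniformly in $\tau$ and $k$.}
\end{equation}
Each eigenvalue in $[0,\ell_{k+1}]$ contributes at least $\sigma$ to $\Phi_\tau$. So their median number is at most $K/\sigma\le\rho_{k+1}n/2$, which proves $(C_{k+1})$.

For $k=k^*$ we have $K=K_0+1$, and \eqref{final} says that $\Phi_T\to0$ in probability. An eigenvalue of $M_T$ below $\lambda_2$ would contribute at least $\gamma-o(1)$ to $\Phi_T$. The proposition follows.
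\end{proof}

\section{Proofs of Theorem~\ref{main} and Corollary~\ref{order}}

\begin{proof}[Proof of Theorem~\ref{main}]
{\it The lower bound.}
We may assume $\lambda_*(t_-)>0$. Rescale so that $1$ is $t_-$-admissible and $1\ge(1-\gamma)\lambda_*(t_-)$. We first pass to a fixed point whose mean is bounded below.

Apply Lemma~\ref{tree} with $t_-$ in place of $t_1$, $a=t_-$ and $b=0$, and let $w=v(\lambda_1)$. The Stieltjes function $1/v(z)$ has a gap, so $w\ge c\,v(-1)$. The variable $v(-1)$ dominates the fixed point of Lemma~\ref{unique}, and hence $\E w\ge c$. Also $I_{t_-}(w,1)\ge\log n$, and $u(\lambda_1)=\max(S_{t_-}(w),1)-\lambda_1$ unless $\Delta>0$. By Lemmas~\ref{arrays} and~\ref{approx}, for any fixed $t_1\in(t_-,t)$ the number $\lambda_2$ is $t_1$-admissible and $\E v_{t_1,\lambda_2}\ge c$. After another rescaling, Proposition~\ref{lower} gives $s_n(A)^2\ge\lambda_2^2$ with probability $1-o(1)$. Take $\gamma$ small.

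{\it The upper bound.}
Suppose that it fails along a subsequence. After rescaling, $\P\{s_n(A)^2>1\}\ge\delta$ for some $\delta>0$, while $(1+\eps)\lambda_*(t_+)\le1$. This includes the case $\lambda_*(t_+)=0$. We show that $\lambda_4$ is $t_+$-admissible, which is a contradiction for small $\gamma$.

Fix $\beta>0$ with $t<(1-2\beta)t_+$. Remove the last $\lceil n^{1-\beta}\rceil$ columns of $A$, and apply Proposition~\ref{pin} to the rest, with $a=t$ and $b=0$. We can fix realizations of the resulting matrix that satisfy its conclusions and for which the conditional probability of $\{s_n(A)^2>1\}$ is at least $\delta/2$. In particular, $M\succeq1$.

Let $g(z)$ be a uniformly chosen diagonal entry of $G(z)$. Put
$$w(z)=R(1/g(z)),\qquad\tilde u(z)=-z+S_t(w(z)).$$
The Stieltjes functions $g$ and $1/w$ have gaps. By Proposition~\ref{pin} and Lemma~\ref{arrays}, for every $p$,
\begin{equation}\label{two}
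\tilde u(z_p)\approx1/g(z_p),\qquad(V_{ii}(z_p))_i\approx w(z_p).
\end{equation}
On $[0,\lambda_0]$ we have $w\ge c\,w(-1)$ and $|w'|\le Cw(-1)$. So if $\tilde u(\lambda_0)\le0$, then $S_t(w(-1))\le C$, and $\tilde u$ has a zero in $[0,\lambda_0]$ at which $|\tilde u'|\le C$. The measure of $1/\tilde u$ then has an atom of size at least $c$ there. By Lemma~\ref{cont}, this has probability $o(1)$.

Write $\bar w=w(\lambda_1)$, so that $\E\bar w\ge c$. We have shown that $S_t(\bar w)>\lambda_0$ and $(1/\tilde u)^\sharp=1/\tilde u(\lambda_1)$ with probability $1-o(1)$. Lemma~\ref{cont} and \eqref{two} now give $1/g(\lambda_1)\approx\max(S_t(\bar w),\lambda_0)-\lambda_1$. Therefore
\begin{equation}\label{sub}
\bar w\la R\bigl(\max(S_t(\bar w),\lambda_2)-\lambda_3\bigr).
\end{equation}
The same lemma shows that the array $w_i=1/(1/V_{ii})^\sharp$, $i\le N$, is $\approx\bar w$. Furthermore $V_{ii}(\lambda_1)\le w_i$. Indeed, if deleting row $i$ leaves $M-\lambda_1$ positive definite, this follows from \eqref{schur}. If it does not, then $V_{ii}(\lambda_1)=1-r_i^TG(\lambda_1)r_i\le0$.

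We claim that, for large $n$,
\begin{equation}\label{rate}
I_{N/n}((w_i)_i,\lambda_2)>(1-2\beta)\log n.
\end{equation}
Suppose not, and restore the removed columns one at a time. Let $A'$ be the current matrix, without the appended rows, and assume $s_{\min}(A')^2>\lambda_1$. Put $V'=1-A'(A'^TA'-\lambda_1)^{-1}A'^T$. Adding columns and removing the appended rows both decrease the diagonal of this matrix, so $V_{ii}'\le V_{ii}(\lambda_1)\le w_i$. The next column $x$ keeps the squared smallest singular value above $\lambda_1$ only if $x^TV'x>\lambda_1$.

By Lemma~\ref{cramer}, $\sum x_i^2w_i\le\lambda_1$ with probability at least $n^{-1+2\beta-o(1)}$. Given the absolute values of the $x_i$, the difference $x^TV'x-\sum x_i^2V'_{ii}$ is a centered Rademacher chaos of degree two. Its $L_4$ norm is at most three times its $L_2$ norm, so it is non-positive with probability at least an absolute constant. Thus each of the $\lceil n^{1-\beta}\rceil$ steps brings the squared smallest singular value down to $\lambda_1$ or less with conditional probability at least $n^{-1+2\beta-o(1)}$. This contradicts our choice of realizations and proves \eqref{rate}.

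Fix $t'$ with $t/(1-2\beta)<t'<t_+$. By \eqref{rate}, (O1), (O2) and the inequality $I_{Kt}\ge KI_t$ for $K\ge1$, we have $I_{t'}(\bar w,\lambda_2)\ge\log n$. The bound \eqref{sub} remains true with $t'$ in place of $t$. By Lemma~\ref{approx}, $\lambda_4$ is $t_+$-admissible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{order}]
Since $\lcol(Kt)\ge K\lcol(t)$ for $K\ge1$, constant factors can be absorbed into the argument of $\lcol$. The upper bound then follows from Theorem~\ref{main} and the inequality $\lambda_*\le\lcol$, which holds because $v\le1$.

For the lower bound, fix $1<t_0<t_1<t_-<t$ and put $c_1=(t_1-t_0)(1-1/t_0)/2$. We may assume that $\lcol(c_1)>0$ and rescale so that $\lcol(c_1)=3$. Let $w$ be the fixed point of Lemma~\ref{unique} for $a=t_0$, $b=0$ and $z=-1$. Its mean is at least $(1-1/t_0)/2$ for large $n$. By concavity,
$$I_{t_1-t_0}(w,2)\ge I_{c_1}(1,2)\ge\log n.$$
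Hence $S_{t_1}(w)\ge S_{t_0}(w)+2$ with probability at least $1-1/n$. By Lemma~\ref{arrays},
$$w=R(1+S_{t_0}(w))\la R\bigl(\max(S_{t_1}(w),2)-1\bigr).$$
Lemma~\ref{approx} shows that $1/2$ is $t_-$-admissible. So $\lambda_*(t_-)\ge\lcol(c_1)/6$, and Theorem~\ref{main} completes the proof.
\end{proof}

\end{document}
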